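\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}

\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\begin{document}

\title{On Gaussian primes in thin strips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For some absolute $\delta>0$ and all large $x$, we show that there are $\asymp x^{4/3-\delta}/\log x$ primes $a^2+b^2$ with $x<a\le x+x^{1/3-\delta}$ and $0<b\le x$. The same holds for the Gaussian primes in any rotation of this rectangle about the origin. The result is unconditional, and passes the exponent $1/3$ at which a direct use of the Riemann hypothesis for Hecke $L$-functions stops.
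\end{abstract}

\maketitle

\section{Introduction}

A basic question about the Gaussian primes is how thin a region of the plane can be while still receiving its share of them. Hardy and Littlewood conjectured that $a^2+b^2$ is prime infinitely often for each fixed $a\ne0$, so that a single vertical line should be enough. The case $a=1$ is Landau's problem. As this is out of reach, one lets $a$ run over a set of integers of size about $x$, takes $b\le x$, and tries to make the set as small as possible. Fouvry and Iwaniec \cite{fouiwa} treated sets with $x(\log x)^{-C}$ elements, and Merikoski \cite{mer} obtained an asymptotic formula for quite general sets with $x^{4/5+\epsilon}$ elements. Friedlander and Iwaniec \cite{friiwa} treated the squares, of which there are $x^{1/2}$.

Our subject is the case of an interval $x<a\le x+H$, that is, of Gaussian primes in a thin strip. The usual approach to primes in small regions is through Hecke $L$-functions and polar boxes, as in the work of Coleman \cite{col} and Stucky \cite{stu}. Combining it with a sieve, Harman, Kumchev and Lewis \cite{hkl} found a Gaussian prime within $O(|z|^{0.53})$ of every large $z$. Hence the strip contains primes once $H$ exceeds a constant times $x^{0.53}$, and we know of no better result in the literature. Lines through the origin are a different matter, since a narrow sector is itself a polar box. For these see Harman and Lewis \cite{harlew}.

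There is a limit to what $L$-functions give directly. Put $T=x/H$. A smoothed strip is a superposition of characters $(z/|z|)^j|z|^{it}$ with $|j|,|t|\ll T$. A line that misses the origin is curved in logarithmic coordinates, so the coefficients are spread over this whole range, with size about $T^{-3/2}$. Square root cancellation over primes for every character then gives an error of about $xT^{1/2}$, against a main term of about $x^2/T$. Thus the Riemann hypothesis for these characters leads to the range $H>x^{1/3+\epsilon}$. (Proofs of the Riemann hypothesis for various Hecke $L$-functions have recently been announced, see for instance \cite{liu}. We do not use them.) To go further one needs cancellation between different characters. We reach the exponent $1/3$ unconditionally, and pass it.

A Gaussian integer is called primary if it is $\equiv1 \bmod 2+2i$. For a complex number $u$ with $|u|=1$, write
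\begin{align}
\ell(z)=\Re(\overline{u}z),\qquad \ell'(z)=\Im(\overline{u}z),
\end{align}
and let $\pi_u(x,H)$ be the number of primary Gaussian primes $p$ with $x<\ell(p)\le x+H$ and $0<\ell'(p)\le x$.

\begin{theorem}\label{main}
For every $\varepsilon_0>0$ there are $\delta>0$ and $x_0$ such that
\begin{align}
\Big|\pi_u(x,H)-\frac{xH}{2\pi\log x}\Big|\le\varepsilon_0\frac{xH}{\log x}
\end{align}
whenever $x\ge x_0$, $|u|=1$ and $x^{1/3-\delta}\le H\le x$.
\end{theorem}

\noindent In particular the expected asymptotic formula holds for $H\ge x^{1/3-o(1)}$, and $\pi_u(x,H)\asymp xH/\log x$ for $H\ge x^{1/3-\delta}$ with an absolute $\delta>0$. Summing over $u=\pm1,\pm i$ gives the first statement of the abstract. If $a+ib$ is primary and has prime norm, then $2a$ is the trace of Frobenius of the curve $Y^2=X^3-X$ at $a^2+b^2$. So $\gg xH/\log x$ rational primes below $5x^2$ have their trace in $(2x,2x+2H]$, in the same range of $H$.

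The value of $\delta$ that comes out of the proof is very small, and we have not tried to optimize it. We do not prove an asymptotic formula for any fixed exponent below $1/3$, because products of three primes of nearly equal size are only bounded, not counted.

The sieve argument follows Harman \cite{har}. As in Heath-Brown's work on $x^3+2y^3$ \cite{hb}, we give up a narrow range of divisors around the cube root. The exponent $1/3$ corresponds to the double large sieve of Bombieri and Iwaniec \cite{bomiwa}, and we improve on that inequality in our situation by an uncertainty principle, Lemma \ref{up}. Uncertainty principles with a power saving for other classes of sets appear in Bourgain and Dyatlov \cite{boudya} and Cohen and Dyatlov \cite{cohdya}. Ours is proved by Weyl--van der Corput differencing in an approximately nilpotent group of operators. Differencing of this kind is familiar from the theory of nilsequences \cite{gretao}.

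\subsection{Gaussian primes}

The letters $d,m,n$ denote primary Gaussian integers and $p$ a primary prime. Every $n$ factors uniquely into primary primes. We write $\mu$ for the M\"obius function and $\tau$ for the number of primary divisors, and we use the standard bounds $\tau(n)\ll|n|^{\epsilon}$ and $\sum_{|n|\le R}\tau(n)^2\ll R^2\log^3R$. As usual $e(y)=e^{2\pi iy}$, the Fourier transform is $\widehat F(\xi)=\int F(y)e(-\xi\cdot y)\,dy$, and the small positive number $\epsilon$ may change from line to line.

\begin{lemma}{\bf Prime number theorem.}\label{pnt}
There is a constant $c>0$ with the following property. If $R\ge4$ and $F$ is a function supported in $R/2\le|z|\le5R$ with Lipschitz constant $L$, then
\begin{align}
\sum_pF(p)=\frac1{2\pi}\int_{\mathbb{C}}\frac{F(z)}{\log|z|}\,d^2z+O\Big((\|F\|_\infty+RL)R^2e^{-c\sqrt{\log R}}\Big).
\end{align}
\end{lemma}
\proof
For some $c>0$, the number of $p$ with $|p|\le R$ in a sector of angle $\theta$ is $\frac{\theta}{2\pi}\operatorname{Li}(R^2)+O(R^2e^{-3c\sqrt{\log R}})$, uniformly in the sector. See \cite{mit}, and also \cite[Chapter 5]{iwakow}. Now cut the annulus into polar boxes with sides about $Re^{-c\sqrt{\log R}}$.
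\endproof

\subsection{Pseudodifferential operators}

Let $T\ge1$. By a symbol we mean a smooth function $\mathfrak{a}(P,Q)$ on $\R^2\times\R^2$, possibly depending on $T$, which is bounded uniformly in $T$ together with each of its derivatives. For $\psi\in L^2(\R^2)$ put
\begin{align}
\Op(\mathfrak{a})\psi(P)=\int_{\R^2}\mathfrak{a}(P,\xi/T)\widehat\psi(\xi)e(P\cdot\xi)\,d\xi.
\end{align}

\begin{lemma}{\bf Symbol calculus.}\label{calc}
For symbols $\mathfrak{a},\mathfrak{b}$ we have $\|\Op(\mathfrak{a})\|\ll1$ and
\begin{align}
\Op(\mathfrak{a})\Op(\mathfrak{b})=\Op\Big(\mathfrak{a}\mathfrak{b}+\frac{\nabla_Q\mathfrak{a}\cdot\nabla_P\mathfrak{b}}{2\pi iT}+\frac{\mathfrak{r}}{T^2}\Big)
\end{align}
for some symbol $\mathfrak{r}$. Each bound involved depends only on bounds for finitely many derivatives of $\mathfrak{a}$ and $\mathfrak{b}$.
\end{lemma}
\proof
This is in \cite[Chapter 4]{zwo}, with semiclassical parameter $(2\pi T)^{-1}$.
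\endproof
\noindent It follows that, for another symbol $\mathfrak{r}$,
\begin{multline}
\label{comm} [2\pi iT\Op(\mathfrak{a}),2\pi iT\Op(\mathfrak{b})]\\
=2\pi iT\Op\big(\nabla_Q\mathfrak{a}\cdot\nabla_P\mathfrak{b}-\nabla_P\mathfrak{a}\cdot\nabla_Q\mathfrak{b}+T^{-1}\mathfrak{r}\big).
\end{multline}

\subsection{Sieve method}

Fix a nonzero smooth function $\Theta\ge0$ supported in $[-1/8,9/8]$. Fix a smooth $\Omega_1\ge0$, supported in $[1/2,4]$ and equal to $1$ on $[3/4,3]$. The function $\Omega(z)=\Omega_1(\ell(z))\Theta(\ell'(z))$ is supported in $1/2\le|z|\le5$. Put $k(y)=H^{-1}\Theta(y/H)$ and
\begin{align}
F(z)=\Omega(z/x)k(\ell(z)-x)=\frac1H\Theta\Big(\frac{\ell(z)-x}{H}\Big)\Theta\Big(\frac{\ell'(z)}{x}\Big).
\end{align}
Let $0<\eta<1/100$. We will show that for some $\delta=\delta(\eta)>0$, all large $x$ and $x^{1/3-\delta}\le H\le x$,
\begin{align}
\label{goal} \sum_pF(p)=(1+O(\eta))\Big(\int\Theta\Big)^2\frac{x}{2\pi\log x},
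\end{align}
with an implied constant independent of $\eta$. Theorem \ref{main} follows by taking for $\Theta$ a close majorant and a close minorant of the indicator function of $(0,1]$, and then taking $\eta$ small. All our estimates are uniform in $u$ and $H$.

Fix a smooth even real function $\rho$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Let $T_0=(\log x)^{100}$ and define $k^\flat$ by $\widehat{k^\flat}(\xi)=\widehat k(\xi)\rho(x\xi/T_0)$. We split $F$ into low and high frequencies:
\begin{align}
F^\flat(z)=\Omega(z/x)k^\flat(\ell(z)-x),\qquad F^\sharp=F-F^\flat.
\end{align}

\begin{proposition}\label{prop}
There is $\delta=\delta(\eta)>0$ such that for $x^{1/3-\delta}\le H\le x$ we have
\begin{align}
\label{typeI} \sum_{|m|\le x^{1/2}}\Big|\sum_nF^\sharp(mn)\Big|\ll\frac{x}{(\log x)^{10}}
\end{align}
and, for any coefficients with $|\alpha_m|\le\tau(m)$ and $|\beta_n|\le\tau(n)$,
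\begin{align}
\label{typeII} \sum_{x^{1/3+\eta}\le|m|\le x^{2/3-\eta}}\ \sum_n\alpha_m\beta_nF^\sharp(mn)\ll_\eta\frac{x}{(\log x)^{10}}.
\end{align}
\end{proposition}

Let us deduce (\ref{goal}). Put $y_0=x^{1/3-2\eta}$ and $y_1=x^{1/3+\eta}$, and let $\mathcal{P}$ be the product of the primes with $|p|<y_0$. Let $r_0$ be the indicator function of the $n$ coprime to $\mathcal{P}$, let
\begin{align}
r_1(n)=\sum_{\substack{p\mid n\\ y_0\le|p|<y_1}}r_0(n/p),
\end{align}
and let $r_2$ be the indicator function of the products $pp'$ with $|p|,|p'|\ge y_1$. Since $y_1^3>5x$, for $x/2\le|n|\le5x$ we have
\begin{align}
\label{sandwich} r_0(n)-r_1(n)-r_2(n)\le\mathbf{1}_{n\text{ prime}}\le r_0(n)-r_2(n).
\end{align}
We claim that
\begin{align}
\label{sharp} \sum_nr_j(n)F^\sharp(n)\ll_\eta\frac{x}{(\log x)^{9}}\qquad(j=0,1,2).
\end{align}

Number the primes in order of increasing modulus, breaking ties in any way. For integers $1\le j,j'\le J$ we have
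\begin{align}
\label{sep} \mathbf{1}_{j<j'}=\int_0^1\Big(\sum_{h=1}^{J}e(h\theta)\Big)e(j\theta)e(-j'\theta)\,d\theta,
\end{align}
and the sum in brackets has $L^1$ norm $O(\log J)$. So a condition that one prime precedes another can be removed at the cost of a factor $\log x$. For $r_2$ we let $p$ be the earlier factor, so that $y_1\le|p|\le(5x)^{1/2}$. Then (\ref{sharp}) follows from (\ref{sep}) and (\ref{typeII}).

For $r_0$ and $r_1$, the sum in (\ref{sharp}) equals
\begin{align}
\sum_{m\in\mathcal{M}}\sum_{d\mid\mathcal{P}}\mu(d)\sum_nF^\sharp(mdn),
\end{align}
where $\mathcal{M}$ is $\{1\}$ or the set of primes with $y_0\le|p|<y_1$. The product $md$ determines $m$ and $d$, so the terms with $|md|<y_1$ are covered by (\ref{typeI}). In the other terms write $d=d_1d_2$, where $d_1$ is the shortest initial product of the primes of $d$ for which $|md_1|\ge y_1$. Then $y_1\le|md_1|<y_0y_1=x^{2/3-\eta}$. The only condition linking $d_2$ to $md_1$ is that the last prime of $d_1$ precedes the first prime of $d_2$. (When $d_2=1$ we give it an index beyond those of all primes dividing $\mathcal{P}$.) We remove this condition by (\ref{sep}), and apply (\ref{typeII}) with the variables $md_1$ and $d_2n$. This proves (\ref{sharp}).

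As $F\ge0$, we obtain from (\ref{sandwich}) and (\ref{sharp}) that
\begin{align}
\label{compare} \sum_pF(p)=\sum_pF^\flat(p)+O\Big(\sum_nr_1(n)|F^\flat(n)|\Big)+o\Big(\frac{x}{\log x}\Big).
\end{align}
Now $k^\flat$ is the convolution of $k$ with $(T_0/x)\widehat\rho(T_0y/x)$, and $k$ is supported in $[-x/8,9x/8]$. Hence
\begin{align}
F^\flat\ll\frac{T_0}{x},\qquad\nabla F^\flat\ll\frac{T_0^2}{x^2},\qquad\int|F^\flat|\ll x,\qquad\int F^\flat\sim x\Big(\int\Theta\Big)^2.
\end{align}
By Lemma \ref{pnt}, the first sum on the right of (\ref{compare}) gives the main term of (\ref{goal}). In the second sum $n$ has at most three prime factors, as $y_0^4>5x$. So that sum is at most a sum of $|F^\flat(mp')|$ over primes $p'$ and over $m=p$ or $m=pp''$, where $y_0\le|p|<y_1$, $|p''|\ge y_0$ and $|m|\le5x/y_0$. By Lemma \ref{pnt} with $R=x/|m|$, the sum over $p'$ is $\ll x|m|^{-2}/\log x$. By Mertens' theorem, $\sum|m|^{-2}\ll\eta$ for large $x$. This proves (\ref{goal}).

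\section{Proof of Proposition \ref{prop}}

We cut $F^\sharp$ into dyadic ranges of frequency and state the two estimates that we need for each range. The function $\rho_1(\xi)=\rho(\xi/2)-\rho(\xi)$ is supported in $1\le|\xi|\le4$, and $\rho(\xi)+\sum_{j\ge0}\rho_1(2^{-j}\xi)=1$. Therefore $F^\sharp=\sum_TF_T$, where $T$ runs over $T_0,2T_0,4T_0,\dots$ and
\begin{align}
\label{FT} F_T(z)=\frac Tx\,\Omega\Big(\frac zx\Big)\phi\Big(T\Big(\frac{\ell(z)}{x}-1\Big)\Big),\qquad\phi(y)=\int G(\xi)e(\xi y)\,d\xi,
\end{align}
with $G(\xi)=\widehat\Theta(HT\xi/x)\rho_1(\xi)$. For all $j,A\ge0$ we have $G^{(j)}\ll_{j,A}(1+HT/x)^{-A}$. Thus the terms with $T>x^{2/3+2\delta}$ contribute $O(x^{-100})$ to $F^\sharp(z)$ and may be discarded. In what follows we use only that $G$ is supported in $1\le|\xi|\le4$ and that $G^{(j)}\ll_j1$.

\begin{lemma}\label{lem1}
For $1\le T\le x$ we have
\begin{align}
\sum_{|m|\le x^{1/2}}\Big|\sum_nF_T(mn)\Big|\ll\frac{x\log x}{T}+Tx^{\epsilon}.
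\end{align}
\end{lemma}

\begin{lemma}\label{lem2}
Let $T,V,W\ge1$. Let $\alpha_v,\beta_w$ be complex numbers supported on Gaussian integers for which $|v|/V$ and $|w|/W$ lie in $[1/10,10]$, and put
\begin{align}
\mathcal{B}=\sum_{v,w}\alpha_v\beta_w\,\phi\Big(T\Big(\frac{\ell(vw)}{VW}-1\Big)\Big).
\end{align}

(i) We have $\mathcal{B}\ll T^{1/2}(1+V/T)(1+W/T)\|\alpha\|_2\|\beta\|_2$.

(ii) For every $0<\kappa<1$ there is $0<\sigma<1/4$, depending only on $\kappa$, such that $\mathcal{B}\ll_\kappa T^{1/2-\sigma}\|\alpha\|_2\|\beta\|_2$ whenever $V,W\le T^{1-\kappa}$.
\end{lemma}

Take $\kappa=\eta/2$ and $\delta=\sigma/6$. Then $T_0\le T\le x^{3/4}$, and Lemma \ref{lem1} gives (\ref{typeI}).

For (\ref{typeII}), we restrict to $V\le|m|<2V$ and put $W=x/V$. Both $V$ and $W$ lie in $[x^{1/3+\eta},x^{2/3-\eta}]$, and we may assume that $W/4\le|n|\le5W$. Thus $\|\alpha\|_2\|\beta\|_2\ll x\log^3x$. We separate the variables in $\Omega(mn/x)$ by Fourier inversion on the group $\mathbb{C}^{\times}$, at a bounded cost. If $T\le x^{2/3-\eta/2}$, then by part (i) the contribution of $F_T$ is
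\begin{align}
\ll\big(T^{3/2}+T^{1/2}(V+W)+xT^{-1/2}\big)\log^3x\ll_\eta x(\log x)^{-47}.
\end{align}
If $x^{2/3-\eta/2}<T\le x^{2/3+2\delta}$, then $V,W\le Tx^{-\eta/2}\le T^{1-\kappa}$, and by part (ii) the contribution is
\begin{align}
\ll_\eta T^{3/2-\sigma}\log^3x\le x^{1-\sigma/6}\log^3x.
\end{align}
There are $O(\log^2x)$ pairs $(T,V)$, so (\ref{typeII}) follows.

\subsection{Sketch}

The heart of the matter is Lemma \ref{lem2}(ii), and we describe it informally. The sum $\mathcal{B}$ measures incidences between points $w$ and lines indexed by $v$. After a projective change of variables it becomes an inner product $\langle\psi_1,\psi_2\rangle$ in $L^2(\R^2)$, and Cauchy--Schwarz gives part (i). The integrality of $\Re v$ confines $\psi_1$ to a comb, on which a smooth function $f$ is within $1/T$ of $V^{-1}\Z$. The integrality of $\Re w$ confines the Fourier transform of $\psi_2$ to a second comb, defined by a function $g$.

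Let $X=2\pi iTf$ act by multiplication, and let $Y=2\pi iTg$ act on the Fourier side. Then $\psi_1$ is almost fixed by $e^{hX}$, and $\psi_2$ by $e^{hY}$, for many small values of $h$, say of size $t$. If $\psi_1$ and $\psi_2$ correlate, then repeated use of Cauchy--Schwarz shows that $\psi_1$ correlates with its images under iterated commutators of these unitary operators. A commutator of length $j$ has a phase of size $Tt^j$. We choose $t$ and $s$ so that $Tt^s$ is large and $Tt^{s+1}$ is small. The commutators of length $s$ are then approximately $e(Th_1\cdots h_sC)$, for one self-adjoint operator $C$. Its symbol is a derivative of $g$ of order $s-1$. Since $g$ is not linear in the projective coordinates, this does not vanish. So the average over the $h_j$ cancels, and there is no correlation.

\section{Proof of Lemma \ref{lem1}}

We identify $\mathbb{C}$ with $\R^2$. By (\ref{FT}), $F_T$ is a function of $\ell(z)$ times a function of $\ell'(z)$. Integrating by parts in each variable, we get
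\begin{align}
\label{Fhat} \widehat{F_T}(\zeta)\ll_Ax\Big(1+\frac{x|\ell(\zeta)|}{T}\Big)^{-A}\big(1+x|\ell'(\zeta)|\big)^{-A}.
\end{align}
Since $G$ vanishes on $[-1,1]$, we also have
\begin{align}
\widehat{F_T}(0)=xT\,\widehat\Theta(0)\int G(\xi)e(-T\xi)\widehat{\Omega_1}(-T\xi)\,d\xi\ll\frac xT.
\end{align}
For fixed $m$, the numbers $mn$ form a coset of the lattice $(2+2i)m\Z[i]$. This lattice has covolume $8|m|^2$, and its dual is contained in $(8|m|^2)^{-1}m\Z[i]$. By Poisson summation,
\begin{align}
\Big|\sum_nF_T(mn)\Big|\le\frac1{|m|^2}\sum_{\nu\in m\Z[i]}\Big|\widehat{F_T}\Big(\frac{\nu}{8|m|^2}\Big)\Big|.
\end{align}
The terms $\nu=0$ contribute $O(xT^{-1}\log x)$ in total.

Consider the terms with $\nu\ne0$ and $M\le|m|<2M$, where $M\le x^{1/2}$. By (\ref{Fhat}), up to a negligible error we may suppose that
\begin{align}
|\ell(\nu)|\le L,\qquad|\ell'(\nu)|\le L/T,\qquad\text{where }L=x^{\epsilon}M^2T/x.
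\end{align}
There are no such $\nu$ unless $L\gg1$. In that case there are $O(Lx^\epsilon)$ of them, because $L/T\le x^\epsilon$. Each is divisible by $O(x^\epsilon)$ numbers $m$. These terms therefore contribute $\ll xM^{-2}Lx^{\epsilon}\ll Tx^{\epsilon}$, and summing over dyadic $M$ proves the lemma.

\section{Proof of Lemma \ref{lem2}}

Write $\bv=v/V$ and $\bw=w/W$. Let $\varrho$ be a sufficiently small absolute constant. Splitting $\mathcal{B}$ into $O(1)$ parts, we may suppose that $\bv$ and $\bw$ lie within $\varrho$ of fixed points $\bv_0$ and $\bw_0$, with moduli in $[1/10,10]$. If $|\ell(\bv\bw)-1|\ge\varrho$ throughout such a part, then the factor $\phi$ is $O(T^{-2})$ there. The part is then $\ll VWT^{-2}\|\alpha\|_2\|\beta\|_2$, which is acceptable in both (i) and (ii). So we assume that
\begin{align}
\label{near} \ell(\bv\bw)=1+O(\varrho).
\end{align}

For $\lambda,\lambda'\in\{1,1+i,i\}$, the substitution
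\begin{align}
(v,w,V,W,u)\mapsto\Big(\lambda v,\ \lambda'w,\ |\lambda|V,\ |\lambda'|W,\ \frac{u\lambda\lambda'}{|\lambda\lambda'|}\Big)
\end{align}
preserves the value and the form of $\mathcal{B}$. It rotates $\bv$ by $\arg\lambda$, rotates $\overline{u}\bw$ by $-\arg\lambda$, and rotates $\overline{u}\bv$ by $-\arg\lambda'$. Of the three available rotations, at most one brings a given vector to an angle of less than $\pi/8$ with a given line. We can therefore choose $\lambda$ to meet the first two of the conditions
\begin{align}
\label{generic} |\Re\bv|\gg1,\qquad|\Im(\overline{u}\bw)|\gg1,\qquad|\Im(\overline{u}\bv)|\gg1,
\end{align}
and $\lambda'$ to meet the third. The constants here do not depend on $\varrho$.

Write $\bv=a+ib$ and $\overline{u}\bw=a'-ib'$, so that $\ell(\bv\bw)=aa'+bb'$. Both $a$ and $b'$ have constant sign and size $\asymp1$. In the integral defining $\phi$ we substitute $y=\xi ab'$. Then
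\begin{align}
\xi(aa'+bb'-1)=\frac{yb}{a}-P(a,y)\cdot Q_w,
\end{align}
where
\begin{align}
P(a,y)=\Big(y,\frac ya\Big),\qquad Q_w=\Big(-\frac{a'}{b'},\frac1{b'}\Big).
\end{align}
Treating the two signs of $\xi$ separately, we may restrict $y$ to an interval $J$ on which $|y|\asymp1$. We separate the variables in the weight $|ab'|^{-1}G(y/(ab'))$ by Mellin inversion, at a bounded cost. It then suffices to estimate
\begin{align}
\mathcal{B}'=\sum_{a\in V^{-1}\Z}\int_JA_a(y)\sum_w\beta'_w\,e(-TP(a,y)\cdot Q_w)\,dy,
\end{align}
where $a$ runs over the values that occur, $\beta'_w\ll|\beta_w|$, and
\begin{align}
A_a(y)\ll\Big|\sum_{\Re v=Va}\alpha_v\,e\Big(\frac{Ty\,\Im v}{Va}\Big)\Big|.
\end{align}
The last sum has period $V|a|/T$ in $y$, so Parseval's identity gives
\begin{align}
\label{Anorm} \sum_a\int_J|A_a(y)|^2dy\ll(1+V/T)\|\alpha\|_2^2.
\end{align}

The points $P(a,y)$ and $Q_w$, together with their unit neighbourhoods, lie in a fixed ball. Fix a smooth even function $\omega\ge0$ on $\R^2$ with integral $1$, supported so close to the origin that $\widehat\omega\ge1/2$ on this ball. Put $\omega_T(P)=T^2\omega(TP)$ and
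\begin{align}
\psi_1(P)&=\frac1{\widehat\omega(P)}\sum_a\int_JA_a(y)\,\omega_T(P-P(a,y))\,dy,\\
\psi_2(P)&=\widehat\omega(P)\sum_w\frac{\overline{\beta'_w}}{\widehat\omega(Q_w)}e(TP\cdot Q_w),
\end{align}
where $\psi_1$ is taken to be zero outside the ball. Integrating over $P$, we find that
\begin{align}
\label{inner} \mathcal{B}'=\langle\psi_1,\psi_2\rangle.
\end{align}

The condition $P(a,y)=P+O(1/T)$ determines both $y$ and $a$ to within $O(1/T)$. Hence $\sum_a\int_J\omega_T(P-P(a,y))\,dy\ll T(1+V/T)$ for every $P$. By Cauchy--Schwarz and (\ref{Anorm}),
\begin{align}
\label{n1} \|\psi_1\|\ll T^{1/2}(1+V/T)\|\alpha\|_2.
\end{align}
Next, $\widehat{\psi_2}(\xi)=\sum_w\overline{\beta'_w}\,\widehat\omega(Q_w)^{-1}\omega(\xi-TQ_w)$. The points $TQ_w$ are $\gg T/W$ apart, so $O((1+W/T)^2)$ terms are nonzero at any $\xi$. Thus
\begin{align}
\label{n2} \|\psi_2\|\ll(1+W/T)\|\beta\|_2.
\end{align}
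Part (i) follows from (\ref{inner}), (\ref{n1}) and (\ref{n2}). For part (ii) we use the following lemma, which is proved in the next section.

\begin{lemma}{\bf Uncertainty principle.}\label{up}
Let $s\ge2$ be an integer and $1\le V,W\le T^{1-2/s}$. Let $f,g$ be smooth real functions on $\R^2$, bounded together with each of their derivatives. Let $U_1,U_2\subset\R^2$ be sets such that for all $P\in U_1$ and $Q\in U_2$,
\begin{align}
\label{comb} \operatorname{dist}(f(P),V^{-1}\Z)\ll\frac1T,\qquad\operatorname{dist}(g(Q),W^{-1}\Z)\ll\frac1T,
\end{align}
and such that the function
\begin{align}
\mathfrak{c}(P,Q)=(\nabla f(P)\cdot\nabla_Q)^{s-1}g(Q)
\end{align}
satisfies $|\mathfrak{c}|\gg1$ on $U_1\times U_2$. If $\psi_1,\psi_2\in L^2(\R^2)$, with $\psi_1$ supported in $U_1$ and $\widehat{\psi_2}$ supported in $TU_2$, then
\begin{align}
\langle\psi_1,\psi_2\rangle\ll T^{-\sigma}\|\psi_1\|\|\psi_2\|,\qquad\sigma=\frac1{2^s\,s(2s+1)}.
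\end{align}
The implied constant depends only on $s$ and on the constants in the hypotheses.
\end{lemma}

Fix an integer $s\ge4/\kappa$. We may assume that $T$ is large. Our substitution enlarged $V$ and $W$ by at most a factor $\sqrt2$, so $V,W\le T^{1-2/s}$. Let $U_1$ and $U_2$ be the $1/T$-neighbourhoods of the sets of points $P(a,y)$ and $Q_w$. They lie in a bounded region on which the second coordinate is bounded away from zero. Writing $u=u_1+iu_2$, we define on this region
\begin{align}
f(P)=\frac{P_1}{P_2},\qquad g(Q)=\frac{u_2-u_1Q_1}{Q_2},
\end{align}
and we extend $f$ and $g$ to $\R^2$ with a fixed smooth cutoff. Then
\begin{align}
f(P(a,y))=a\in V^{-1}\Z,\qquad g(Q_w)=u_1a'+u_2b'=\Re\bw\in W^{-1}\Z,
\end{align}
which gives (\ref{comb}).

It remains to bound $\mathfrak{c}$ from below. At $P=P(a,y)$ we have $\nabla f(P)=P_2^{-1}(1,-a)$, and
\begin{align}
\frac{d}{dr}\,g\big(Q+r(1,-a)\big)=\frac{\Delta}{(Q_2-ar)^2},\qquad\Delta=a(u_2-u_1Q_1)-u_1Q_2.
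\end{align}
Therefore $\mathfrak{c}(P,Q)=(s-1)!\,a^{s-2}P_2^{1-s}Q_2^{-s}\Delta$. At $Q=Q_w$, for any $\bv=a+ib$ in our range,
\begin{align}
\Delta=au_2-bu_1+u_1\frac{aa'+bb'-1}{b'}=-\Im(\overline{u}\bv)+O(\varrho)
\end{align}
by (\ref{near}). By (\ref{generic}) we get $|\Delta|\gg1$ if $\varrho$ is small enough. So $|\mathfrak{c}|\gg1$ at these points, and hence on $U_1\times U_2$. Part (ii) now follows from Lemma \ref{up} together with (\ref{inner}), (\ref{n1}) and (\ref{n2}).

\section{Proof of Lemma \ref{up}}

We may assume that $\|\psi_1\|=\|\psi_2\|=1$ and that $T$ is large. Error terms for vectors and operators are meant in norm. Put $t=T^{-2/(2s+1)}$, so that
\begin{align}
\label{tsize} Tt^s=t^{-1/2},\qquad Tt^{s+1}=t^{1/2},\qquad V/T\le t^2,\qquad W/T\le t^2.
\end{align}
Regard $f$ as a function of $P$ and $g$ as a function of $Q$. Define the bounded skew-adjoint operators
\begin{align}
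X=2\pi iT\Op(f),\qquad Y=2\pi iT\Op(g),\qquad Z=[\dots[[Y,X],X],\dots,X],
\end{align}
where $X$ occurs $s-1$ times in $Z$. By (\ref{comm}), every iterated commutator of $X$ and $Y$ of length at most $s+1$ has norm $O(T)$. Also $Z=2\pi iTC$, where $C$ is self-adjoint and $C=\Op(\mathfrak{c})+O(1/T)$.

The bound $|\mathfrak{c}|\gg1$ persists on neighbourhoods of $U_1$ and $U_2$ of some fixed radius. Choose functions $0\le\chi_1(P),\chi_2(Q)\le1$ with bounded derivatives, supported in these neighbourhoods and equal to $1$ on $U_1$ and $U_2$ respectively. Put $\psi=\Op(\chi_2)\psi_1$. Then $\|\psi\|\le1$ and $\langle\psi_1,\psi_2\rangle=\langle\psi,\psi_2\rangle$. Since $\psi=\Op(\chi_2)\Op(\chi_1)\psi_1$ and $\chi_1\chi_2/\mathfrak{c}$ is a symbol, Lemma \ref{calc} gives
\begin{align}
\label{elliptic} \psi=C\psi'+O(1/T),\qquad\text{where }\psi'=\Op(\chi_1\chi_2/\mathfrak{c})\psi_1,\quad\|\psi'\|\ll1.
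\end{align}

Suppose that $h\in(V/T)\Z$ and $|h|\le t$. By (\ref{comb}), $hTf$ is within $O(t)$ of an integer on $U_1$, so $e^{hX}\psi_1=\psi_1+O(t)$. Moreover $\|[e^{hX},\Op(\chi_2)]\|\le|h|\,\|[X,\Op(\chi_2)]\|\ll t$. This proves the first of the relations
\begin{align}
\label{invX} e^{hX}\psi&=\psi+O(t)\qquad\text{for }h\in(V/T)\Z,\ |h|\le t,\\
\label{invY} e^{hY}\psi_2&=\psi_2+O(t)\qquad\text{for }h\in(W/T)\Z,\ |h|\le t.
\end{align}
The second follows from (\ref{comb}) on the Fourier side.

We now difference. Let $\mathcal{H}=(0,t]\cap(V/T)\Z$ and $\mathcal{H}'=(0,t]\cap(W/T)\Z$. Let $h_1,\dots,h_s$ be independent random variables. Here $h_1$ is the difference of two independent uniform elements of $\mathcal{H}'$, and each of $h_2,\dots,h_s$ is formed in the same way from $\mathcal{H}$. Define unitary operators
\begin{align}
R_1=e^{h_1Y},\qquad R_j=R_{j-1}^{-1}e^{-h_jX}R_{j-1}e^{h_jX}\qquad(2\le j\le s).
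\end{align}
By (\ref{invY}) and Cauchy--Schwarz,
\begin{align}
|\langle\psi,\psi_2\rangle|^2\le\big\|\E_{h\in\mathcal{H}'}e^{-hY}\psi\big\|^2+O(t)=\E\langle R_1\psi,\psi\rangle+O(t).
\end{align}
For any unitary $R$ and any $j\ge2$, two applications of (\ref{invX}) give
\begin{align}
|\langle R\psi,\psi\rangle|^2&\le\big\|\E_{h\in\mathcal{H}}e^{-hX}R\psi\big\|^2+O(t)\\
\nonumber&=\Re\,\E_{h_j}\langle R^{-1}e^{-h_jX}Re^{h_jX}\psi,\psi\rangle+O(t).
\end{align}
We use this with $R=R_1,\dots,R_{s-1}$ in turn, each time applying Cauchy--Schwarz to the earlier variables. All the inner products are at most $1$ in modulus, so we obtain
\begin{align}
\label{weyl} |\langle\psi_1,\psi_2\rangle|^{2^s}\le|\E\langle R_s\psi,\psi\rangle|+O(t).
\end{align}

The key point is that, uniformly in $h_1,\dots,h_s$,
\begin{align}
\label{bch} R_s=e^{h_1\cdots h_sZ}+O(Tt^{s+1}).
\end{align}
To prove this, write $R_s=e^{L_1}\cdots e^{L_N}$, where $N$ depends only on $s$ and each $L_i$ is $\pm h_1Y$ or some $\pm h_jX$. For $0\le y\le1$ put $R(y)=e^{yL_1}\cdots e^{yL_N}$. With $\operatorname{ad}L=[L,\cdot\,]$ we have
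\begin{align}
\label{logder} R'(y)R(y)^{-1}=\sum_{i=1}^Ne^{y\operatorname{ad}L_1}\cdots e^{y\operatorname{ad}L_{i-1}}L_i.
\end{align}
Each map $e^{y\operatorname{ad}L_i}$ is conjugation by a unitary operator, and so preserves norms. Hence if $M$ is an iterated commutator of length $1\le j\le s$ in $L_1,\dots,L_N$, Taylor's formula gives
\begin{align}
\Big\|e^{y\operatorname{ad}L_i}M-\sum_{r=0}^{s-j}\frac{y^r}{r!}(\operatorname{ad}L_i)^rM\Big\|\le\|(\operatorname{ad}L_i)^{s-j+1}M\|\ll Tt^{s+1}.
\end{align}
We apply this repeatedly in (\ref{logder}), working from the inside out. Later conjugations do not enlarge the errors. We find that, up to $O(Tt^{s+1})$, the operator $R'(y)R(y)^{-1}$ equals the part of degree at most $s$ of its expansion as a formal power series in noncommuting variables $X$ and $Y$.

This part is easily computed. For formal series $A,B$ with constant term $1$, we have $A^{-1}B^{-1}AB=1+A^{-1}B^{-1}[A-1,B-1]$. By induction, the formal series $R(y)$ equals $1+y^sZ'$ plus terms of degree greater than $s$, where $Z'=h_1\cdots h_sZ$. Returning to operators, we conclude that
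\begin{align}
R'(y)R(y)^{-1}=sy^{s-1}Z'+O(Tt^{s+1}).
\end{align}
As $e^{-y^sZ'}$ and $R(y)$ are unitary, the derivative of $e^{-y^sZ'}R(y)$ is $O(Tt^{s+1})$. Integrating over $0\le y\le1$ proves (\ref{bch}).

For real $\lambda$ let $\Phi(\lambda)=\E\,e(Th_1\cdots h_s\lambda)$. By (\ref{bch}) and (\ref{tsize}), we have $\E R_s=\Phi(C)+O(t^{1/2})$. Inserting this and (\ref{elliptic}) into (\ref{weyl}), and using the spectral theorem, we get
\begin{align}
\label{last} |\langle\psi_1,\psi_2\rangle|^{2^s}\ll\sup_{|\lambda|\le\|C\|}|\lambda\Phi(\lambda)|+t^{1/2}.
\end{align}

Let $0<|\lambda|\le\|C\|\ll1$ and put $\gamma=t^{1/(2s)}$. The progressions $\mathcal{H}$ and $\mathcal{H}'$ have steps at most $t^2$, so the probability that $|h_j|<\gamma t$ for some $j<s$ is $O(\gamma)$. Fix $h_1,\dots,h_{s-1}$ outside this event, and let $\theta=Th_1\cdots h_{s-1}\lambda$. By (\ref{tsize}),
\begin{align}
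|\theta|\,V/T\ll t^{1/2},\qquad t|\theta|\ge t^{-1/2}\gamma^{s-1}|\lambda|=|\lambda|/\gamma.
\end{align}
Summing a geometric series, we obtain
\begin{align}
\E_{h_s}e(\theta h_s)=\big|\E_{h\in\mathcal{H}}\,e(\theta h)\big|^2\le\big|\E_{h\in\mathcal{H}}\,e(\theta h)\big|\ll\frac1{t|\theta|}\le\frac{\gamma}{|\lambda|}.
\end{align}
Thus $\lambda\Phi(\lambda)\ll\gamma$. The right hand side of (\ref{last}) is therefore $\ll\gamma=T^{-1/(s(2s+1))}$, and the lemma follows.

\end{document}
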